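\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\vf{\varphi}\def\e{\varepsilon}\def\un{\underline}\def\wh{\widehat}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\cA{\mathcal A}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\m{\mathsf m}
\DeclareMathOperator{\li}{li}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\NUH}{NUH}\DeclareMathOperator{\pr}{pr}
\newcommand{\hd}[1]{\medskip\noindent{\sc #1}}

\title[Closed orbits of Reeb flows]{A power saving in the count of closed orbits for three dimensional Reeb flows with positive topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count the closed orbits of $C^\infty$ Reeb flows with topological entropy $h>0$ on closed three dimensional manifolds. If the orbits which are exponentially close to degenerate are left out, the number with period at most $T$ is $k\li(e^{hT})+O(e^{(h-\e)T})$, where $k$ is the number of ergodic measures of maximal entropy. In particular, the geodesic flow of a closed $C^\infty$ surface with $h>0$ has at least $\li(e^{hT})-O(e^{(h-\e)T})$ closed orbits of period at most $T$, whatever its curvature.
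\end{abstract}
\maketitle

\section{Introduction}

This paper counts, up to an exponentially small relative error, the closed orbits of $C^\infty$ Reeb flows with topological entropy $h>0$ on closed three dimensional manifolds.

Lima and Sarig \cite{LS} built symbolic dynamics for three dimensional flows with positive speed. They deduced that a $C^\infty$ flow of this kind with $h>0$ has at least $Ce^{hT}/T$ closed orbits of length at most $T$, for some $C>0$ and all large $T$. Their coding has been extended to all $\chi$--hyperbolic measures at once \cite{BCL}, to higher dimension \cite{LMN}, and to flows with fixed points \cite{LL,BCLLY}, where the bound keeps the same form. Formulas with a power saving are known under uniform hyperbolicity, e.g.\ for hyperbolic surfaces \cite{H,Na}, negatively curved surfaces \cite{PS}, and mixing Anosov flows in dimension three \cite{TZ}. We assume no hyperbolicity, so the following cases are included:
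\begin{enumerate}[(1)]
\item {\em Geodesic flows with $h>0$} of Riemannian or Finsler metrics on any closed surface. Conjugate points and positive curvature are allowed.
\item {\em Reeb flows with $h>0$} which have elliptic orbits and invariant tori.
\end{enumerate}

We first state what this gives for the set of all closed orbits. Throughout, closed orbits are simple (traversed once) and are identified with their traces. The period of $\gamma$ is called its {\em length} $\ell(\gamma)$.

\begin{thm}\label{ThmLower}
Let $\vf$ be a $C^\infty$ Reeb flow with topological entropy $h>0$ on a closed three dimensional manifold. There are $\e,C>0$ s.t.\ for all $1\leq T'<T$,
$$
\#\{\gamma:T'<\ell(\gamma)\leq T\}\geq\int_{T'}^T\frac{e^{ht}}{t}\,dt-Ce^{(h-\e)T}.
$$
\end{thm}

So the bound of \cite{LS} holds with the optimal density even in windows of size $e^{-\e T/2}$. The left side can be infinite, as it is when a surface contains a flat cylinder. An exact formula must therefore leave some orbits out.

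\hd{Nondegenerate orbits:} Let $P_\gamma$ be the linearized return map of $\gamma$. Given $K>0$, we call $\gamma$ {\em $K$--nondegenerate} if $|\det(I-P_\gamma)|\geq e^{-K\ell(\gamma)}$. Let $\pi_K(T)$ be the number of such orbits, hyperbolic or elliptic, with $\ell(\gamma)\leq T$. Write $\li(x):=\int_2^x du/\log u$.

\begin{thm}\label{ThmMain}
Let $\vf$ be as in Theorem \ref{ThmLower}, and let $k$ be the number of its ergodic measures of maximal entropy. There is $\e>0$ s.t.\ for every $K>0$,
$$
\pi_K(T)=k\li(e^{hT})+O(e^{(h-\e)T}).
$$
For each $0<\chi'<h$ the same formula, with $\e$ depending on $\chi'$, counts the closed orbits with Lyapunov exponent larger than $\chi'$.
\end{thm}

The point of the theorem is its error term. No such error term exists for general flows, even mixing ones; see \S\ref{SecCount}. The closest earlier results are those of Pollicott and Sharp \cite{PS} in negative curvature, and of Liao and Tong \cite{LT}, who obtained exponential remainders for $C^\infty$ surface diffeomorphisms. In discrete time a spectral gap is enough. For flows one also needs cancellation in $\sum_\gamma e^{ib\ell(\gamma)}$ at exponentially large frequencies $b$.

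In part 1 we show that all but an exponentially small proportion of the nondegenerate orbits have good hyperbolicity. We use Yomdin theory, in the spirit of \cite{Bu2,BCS,BCS2,BLY}.

In part 2 we code these orbits one-to-one by $k$ full shifts, starting from \cite{BCL}. The contact form gives two-sided bounds for the temporal distance of the roof function.

In part 3 we run Dolgopyat's cancellation argument \cite{D} directly on the symbolic space, and count. Versions of this argument with infinitely many branches appear in \cite{BV,LP}. As in \cite{TZ}, a recurrence estimate takes the place of a doubling property of the measure.

\subsection*{Standing assumptions}
$M$ is a closed three dimensional manifold, $\lambda$ is a $C^\infty$ contact form, $X$ is its Reeb field, and the flow $\vf$ of $X$ has entropy $h>0$. Let $f:=\vf^1$, $\xi:=\ker\lambda$ and $A^t:=d\vf^t|_\xi$. We use a metric in which $X$ is a unit normal to $\xi$ and $d\lambda$ is the area form of $\xi$. Thus $\det A^t=1$.

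The entropy is upper semicontinuous on invariant measures \cite{Ne}. There are finitely many ergodic measures of maximal entropy $\mu_1,\dots,\mu_k$, with $k\geq1$ (\cite{Z}, see also \cite{BLY}). By Ruelle's inequality their positive exponents are at least $h$.

An {\em $(n,\delta)$--ball} is a set $\{y:\operatorname{dist}(f^jx,f^jy)\leq\delta,\ 0\leq j\leq n\}$. The letters $C,c$ denote positive constants which may change from line to line, and $a\asymp a'$ means $ca\leq a'\leq Ca$.

\part{Typical closed orbits}

\section{Exceptional families}

\subsection*{Basic definitions}
We mark a point and a direction on every closed orbit of length $\ell\geq1$, using the following lemma. It is proved in the appendix.

\begin{lem}\label{LemMark}
There are $x_\gamma\in\gamma$ and a unit vector $v_\gamma\in\xi_{x_\gamma}$ s.t.\ $|A^tv_\gamma|\geq c/\ell$ for $0\leq t\leq\ell$, and s.t.\ either $|A^\ell v_\gamma|\leq C\ell$, or $\gamma$ is hyperbolic and $v_\gamma$ is its unstable direction.
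\end{lem}

Let $\wh\vf$ be the flow induced by $A^t$ on the bundle $\wh M$ of lines in $\xi$. Let $\wh\mu_\gamma$ be the normalized time measure on $\{\wh\vf^t(\R v_\gamma):0\leq t\leq\ell\}$, and let $\mu_\gamma$ be its projection to $M$.

\hd{Typical sequence:} A sequence of closed orbits $\gamma_n$ s.t.\ $\ell(\gamma_n)\to\infty$ and $\wh\mu_{\gamma_n}$ converges to the lift, along the unstable directions, of a measure of maximal entropy (not necessarily ergodic).

\hd{Exceptional family:} A family of closed orbits which contains no typical sequence. Finite unions of exceptional families are exceptional.

\begin{thm}\label{ThmExc}
If $\mathcal F$ is exceptional, there is $h'<h$ s.t.\ for every $K$, the number of $K$--nondegenerate $\gamma\in\mathcal F$ with $\ell(\gamma)\leq T$ is $O(e^{h'T})$.
\end{thm}

\subsection*{Reparametrizations}
Embed $M$ in a Euclidean space and fix integers $r,N$. A {\em $\delta$--chart} is a $C^r$ map $\phi:[0,1]^3\to M$ with $\|D^j\phi\|\leq\delta$ for $1\leq j\leq r$. It is an {\em $(n,\delta)$--chart} if $f^{iN}\phi$ is a $\delta$--chart whenever $0\leq iN\leq n$. A self-map $\theta$ of the cube is {\em admissible} if $\|D\theta\|\leq1$ and $\phi\theta$ is a $\delta$--chart for every $\delta$--chart $\phi$.

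\begin{lem}\label{LemYom}
Given $\eta>0$, take $r$ large, then $N$ large, then $\delta$ small. Let $\phi$ be a $\delta$--chart. Each set below is covered by the images of the stated number of admissible maps $\theta$ for which $f^N\phi\theta$ is a $\delta$--chart:
\begin{enumerate}[{\rm(a)}]
\item the pre-image under $f^N\phi$ of a ball of radius $\delta$: at most $e^{\eta N}$ maps;
\item the set where $\|D(f^N\phi)\|\leq B\delta$, for any $B\geq1$: at most $B^3e^{\eta N}$ maps.
\end{enumerate}
\end{lem}

This is the method of Yomdin and Gromov \cite{Y,G}; see the appendix.

\begin{lem}\label{LemLocal}
Given $K,\eta>0$ there is $\delta>0$ s.t.\ for large $n$, every $(n,\delta)$--ball meets at most $Ce^{2\eta n}$ $K$--nondegenerate orbits with length in $[n,n+1)$.
\end{lem}

\begin{proof}
By Lemma \ref{LemYom}(a), the ball is covered by $Ce^{\eta n}$ $(n,\delta)$--charts. Fix one of them, $\phi$. After cutting $[n,n+1)$ into boundedly many short intervals, we may assume that all the lengths are close to one number $t$, and that some such orbit meets the image of $\phi$.

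Let $D\subset\R^2$ parametrize a transverse disc through $\phi(0)$, let $\pr$ be the flow box projection to $D$, and let $G:=\pr\circ\vf^t|_D$. If $\delta$ is small, then
$$
\Xi:=\pr\circ\vf^t\circ\phi-\pr\circ\phi=(G-\mathrm{Id})\circ\pr\circ\phi
$$
is defined on the whole cube, with $C^r$ norm bounded independently of $n$.

Each orbit which meets the image of $\phi$ gives a zero of $\Xi$ and a fixed point of $G$. At this point $\|(DG-I)^{-1}\|\leq e^{(C+2K)n}$, and $\|G\|_{C^2}\leq e^{Cn}$ on its $e^{-Cn}$--neighborhood. Hence there is $K'$, depending only on $K$ and $\vf$, s.t.\ the point is surrounded by a circle which encloses no other fixed point and on which $|G-\mathrm{Id}|\geq e^{-K'n}$.

Cut the cube into cubes of side about $e^{-2K'n/r}$. On each of them $\Xi$ is within $Ce^{-2K'n}$ of a polynomial $Q$ of degree less than $r$. The set $\{|Q|\leq Ce^{-2K'n}\}$ contains the zeros of $\Xi$. It is semialgebraic, so it has at most $C(r)$ connected components. The image of a component under $\pr\circ\phi$ cannot cross one of the circles, so it contains at most one of our fixed points. This gives at most $Ce^{6K'n/r}$ orbits per chart. Take $r\geq6K'/\eta$.
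\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmExc}]
There are finitely many $K$--nondegenerate orbits of bounded length, since otherwise some return map would have a non-isolated nondegenerate fixed point.

The limit points of $\wh\mu_\gamma$ as $\gamma\in\mathcal F$ and $\ell(\gamma)\to\infty$ form a compact set of invariant measures. By compactness and Lemma \ref{LemLocal}, it is enough to prove the following for each limit point $\wh\mu$.

\hd{Claim.} {\em There are a neighborhood $U$ of $\wh\mu$ and $h''<h$ s.t.\ for every $\delta'>0$, some collection of $C(\delta')e^{h''n}$ $(n,\delta')$--balls meets every $\gamma$ with $\wh\mu_\gamma\in U$ and $\ell(\gamma)\in[n,n+1)$.}

\medskip
Let $\mu$ be the projection of $\wh\mu$. Suppose $h_\mu(\vf)<h$. By upper semicontinuity, $\mu$ has a closed convex neighborhood $V$ whose invariant measures have entropy at most some $h_0<h$. Take maximal $(n,\delta')$--separated sets among the points $x_\gamma$ with $\mu_\gamma\in V$ and $\ell(\gamma)\in[n,n+1)$. Misiurewicz's proof of the variational principle \cite[Thm 8.6]{W}, followed by averaging along the flow, gives an invariant measure in $V$ whose entropy is at least their growth rate. So the claim holds with any $h''>h_0$.

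Now suppose $h_\mu(\vf)=h$. By the Oseledets theorem, $\wh\mu$ is carried by the stable and unstable directions. Since $\mathcal F$ is exceptional, its stable part $\wh\mu^s$ has mass $\beta>0$. Set $\eta:=\beta h/10$, and $\psi(\R v):=\log^+|A^Nv|$ for unit vectors $v$.

Choose $r,N,\delta$ as in Lemma \ref{LemYom}, with $N$ so large that $3\int\psi\,d\wh\mu^s\leq\eta N$. Choose $m$ s.t.\ $M$ is covered by $e^{(h+\eta)Nm}$ $(Nm,\delta)$--balls. The continuous function
$$
\Psi:=\min\Bigl\{hNm,\ 3\sum_{i<m}\psi\circ\wh\vf^{iN}\Bigr\}
$$
satisfies $\int\Psi\,d\wh\mu\leq(h-\beta h+\eta)Nm$. Let $U$ be the set of measures for which this integral is less than $(h-\beta h+2\eta)Nm$.

Suppose $\wh\mu_\gamma\in U$. By averaging, we can move $(x_\gamma,v_\gamma)$ for a time less than $Nm$ to a point $x$ and a unit vector $v$ s.t.
\begin{equation}\label{EqRuns}
\sum_{0\leq i<n/Nm}\Psi(\wh\vf^{iNm}(\R v))\leq(h-\beta h+2\eta)n+C.
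\end{equation}
Call the intervals $[iNm,(i+1)Nm]$ {\em runs}. The {\em type} of $\gamma$ records the integer parts of $\psi(\wh\vf^{iN}(\R v))$, and which term attains the minimum in $\Psi$ on each run. For large $N$ there are at most $Ce^{\eta n}$ types.

Fix a type. Start with $Cn^6$ charts of size $\delta n^{-2}$ which cover $M$, and refine them every $N$ units of time so as to keep covering the points $x$ of this type. On a run where $\Psi=hNm$, apply Lemma \ref{LemYom}(a) $m$ times for each of the $(Nm,\delta)$--balls. This multiplies the number of charts by at most $e^{\Psi+2\eta Nm}$.

On the other runs we use Lemma \ref{LemYom}(b). Let $\phi$ be the chart at time $t=iN$. Let $w\in T_xM$ be the image of a unit vector under $D\phi$, and let $w'$ be its component in $\xi$. Then $|w|\leq\delta n^{-2}$ and $|A^tw'|\leq\delta$, up to constants of the embedding. The component of $w$ along $X$ does not grow. Also $|d\lambda(A^tw',A^tv)|\leq C\delta n^{-2}$ and $|A^tv|\geq c/n$, so the component of $A^tw'$ orthogonal to $A^tv$ is $O(\delta/n)$. Therefore, for large $n$,
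$$
|df^{t+N}w|\leq C\delta\exp\psi(\wh\vf^t(\R v)),
$$
with $C$ independent of $N$. So if $N$ is large, this run also costs at most $e^{\Psi+2\eta Nm}$.

By (\ref{EqRuns}), we end with at most $Cn^6e^{(h-\beta h/2)n}$ $(n,\delta)$--charts in total. Each of them is covered by $C(\delta')$ $(n,\delta')$--balls.
\end{proof}

\subsection*{Non-uniform hyperbolicity}
Fix $\chi:=h/2$. Let $\NUH$ be the non-uniformly hyperbolic set of \cite{BCL} with parameter $\chi$. It is invariant, and it contains the closed orbits with exponent larger than $\chi$. At $x\in\NUH$ there are stable and unstable unit vectors $e^s,e^u\in\xi_x$, at an angle $\alpha(x)\in(0,\pi)$, s.t.
$$
s(x)^2:=\int_0^\infty e^{2\chi t}|A^te^s|^2dt<\infty,\qquad u(x)^2:=\int_0^\infty e^{2\chi t}|A^{-t}e^u|^2dt<\infty.
$$
For a small $\e_0>0$, let
$$
L(x):=1+\frac{\sqrt{s(x)^2+u(x)^2}}{\sin\alpha(x)},\qquad L^*(x):=\sup_{t\in\R}e^{-\e_0|t|}L(\vf^tx).
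$$
Both functions change by a bounded factor in unit time.

\begin{lem}\label{LemTyp}
Let $\gamma_n$ be a typical sequence. Then $\gamma_n$ is eventually hyperbolic, with exponent at least $h-o(1)$. For every $\kappa>0$ there is $L_0$ s.t.\ $\mu_{\gamma_n}\{L^*\leq L_0\}\geq1-\kappa$ for large $n$.
\end{lem}

\begin{proof}
The number $\frac1\ell\log|A^\ell v_\gamma|$ is the $\wh\mu_\gamma$--integral of a fixed continuous function. Along $\gamma_n$ it therefore tends to a limit which is at least $h$. By Lemma \ref{LemMark}, the first statement holds and $v_{\gamma_n}=e^u$.

Fix a small $\eta>0$. For large $N$ the open set $G:=\{\R v:|A^Nv|>e^{0.9hN}|v|\}$ has limit measure larger than $1-\eta\kappa/2$. The same then holds for $\wh\mu_{\gamma_n}$ with $n$ large. By the maximal inequality, all $x\in\gamma_n$ outside a set of measure $\kappa$ spend at most a fraction $\eta$ of every interval $[0,t]$ and $[-t,0]$ outside $G$.

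For such $x$ let $\Phi(t):=\log|A^te^u(x)|$. Integrating $\frac1N[\Phi(\cdot+N)-\Phi(\cdot)]$ gives
$$
\Phi(t_2)-\Phi(t_1)\geq0.9h(t_2-t_1)-C\eta(|t_1|+|t_2|)-CN\qquad(t_1\leq t_2).
$$
In orthonormal frames whose first vector is $e^u$, the cocycle is triangular with determinant one. Solving for the stable direction, we get for $y\in\gamma_n$
$$
|\cot\alpha(y)|\leq C\sum_{j\geq0}|A^je^u(y)|^{-2},\qquad |A^te^s(y)|=\frac{\sin\alpha(y)}{|A^te^u(y)|\sin\alpha(\vf^ty)}.
$$
These three relations give $L(\vf^tx)\leq C(N)e^{C\eta|t|}$. Take $\eta\leq\e_0/C$.
\end{proof}

\part{Symbolic dynamics}

\section{A one-to-one coding of closed orbits}

\subsection*{The Markov flow}
We use the notation of \cite{LS}. Let $\Sigma$ be the space of two-sided paths on a countable graph, with shift $\sigma$. Let $\sigma_r:\Sigma_r\to\Sigma_r$ be its suspension under a H\"older roof $r$ bounded away from zero and infinity, with the Bowen-Walters metric. The {\em regular parts} $\Sigma^\#,\Sigma_r^\#$ are given by the paths in which some symbol recurs infinitely often in the future, and some symbol recurs infinitely often in the past.

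\begin{thm}[Buzzi, Crovisier and Lima \cite{BCL}]\label{ThmBCL}
For all small $\e_0$ there are a locally compact topological Markov flow and a H\"older map $\wh\pi:\Sigma_r\to M$ with $\wh\pi\circ\sigma_r^t=\vf^t\circ\wh\pi$, s.t.:
\begin{enumerate}[$(1)$]
\item $\wh\pi$ is finite-to-one on $\Sigma_r^\#$. The set $\wh\pi(\Sigma_r^\#)\subset\NUH$ has full measure for every invariant measure whose exponents on $\xi$ lie outside $[-\chi,\chi]$.
\item $\wh\pi$ has a measurable equivariant right inverse $\iota$, with values in $\Sigma_r^\#$, defined almost everywhere for each such measure.
\item The unstable direction at $\wh\pi(z)$ is a H\"older function of $z$.
\item A subset of $\Sigma_r^\#$ is relatively compact in $\Sigma_r$ iff $L^*\circ\wh\pi$ is bounded on it.
\item If $\un R\in\Sigma^\#$, $\un S\in\Sigma$ and $R_0=S_0$, then $x=\wh\pi(\un R,0)$ and $\wh\pi(\un S,0)$ lie in the same disc of a fixed finite family of disjoint transverse discs, at distance at most $\e_0L(x)^{-12}$. These discs have embedded flow boxes of height larger than $2\sup r$.
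\end{enumerate}
\end{thm}

Items (1)--(3) belong to the detailed statement of the main theorem of \cite{BCL}; the map $\iota$ is the itinerary in the Markov partition. Items (4) and (5) restate the inverse theorem of that paper. Indeed, each symbol lies in one of its double charts, and each chart contains finitely many symbols. Only finitely many charts exceed a given size. By the inverse theorem, the size of the chart is comparable to the parameter $q(x)$ of any regular point $x$ which it codes. This parameter is comparable to a negative power of $L^*(x)$, and it is $o(\e_0)L(x)^{-12}$.

We write $\wh\pi(\un R)$ for $\wh\pi(\un R,0)$. By (1), $\wh\pi$ preserves the entropy of invariant measures, and regular pre-images of periodic points are periodic. An irreducible component of $\Sigma_r$ carries at most one measure of entropy $h$, and this measure has full support in the component (\cite{BS}, see \cite[\S6]{LS}).

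Call two regular points {\em partners} if they have the same image.

\begin{lem}\label{LemProper}
Suppose $z_n\to z$, all these points are regular, and $z_n'$ is a partner of $z_n$. Then a subsequence of $z_n'$ converges to a partner of $z$.
\end{lem}

\begin{proof}
By (4), the partners of the regular points of a compact set lie in a compact set. So a subsequence of $z_n'$ tends to some $z'$, and $\wh\pi(z')=\wh\pi(z)$. The orbit of $z$ visits the interior of some compact set at times $t_j\to\pm\infty$. For each $j$ and large $n$, so does the orbit of $z_n$. Hence all the points $\sigma_r^{t_j}z'$ lie in one compact set, and $z'$ is regular.
\end{proof}

\subsection*{Pesin charts}
The chart at $x\in\NUH$ is $(z^u,z^s)\mapsto\exp_x\bigl(z^ue^u/u(x)+z^se^s/s(x)\bigr)$. Its Lipschitz constant is at most $C$, and that of its inverse is at most $CL(x)$. The flow holonomy from the chart at $f^jx$ to the chart at $f^{j+1}x$ has the form
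$$
F_j=\operatorname{diag}(a_j,a_j')+G_j,\qquad |a_j|\geq e^\chi,\quad|a_j'|\leq e^{-\chi},
$$
with $G_j(0)=0$ and $\|DG_j(z)\|\leq CL(f^jx)|z|$.

\hd{Following:} An orbit {\em follows $x$} on an interval of integers if it crosses these charts at points $z_j$ with $z_{j+1}=F_j(z_j)$ and $|z_j|\leq\e_0^{1/2}L(f^jx)^{-2}$.

\medskip
In these boxes $\|DG_j(z)\|\leq|z|^{1/2}\leq\e_0^{1/4}$. By (5), an orbit whose code agrees with a regular code of $x$ on some stretch stays within $C\e_0L^{-12}$ of the orbit of $x$ there. So it follows $x$ on that stretch. The next lemma is standard, and is proved in the appendix.

\begin{lem}\label{LemHP}
For every $L_0$ there is $\rho>0$ s.t.\ the following holds when $L^*(x)\leq L_0$.
\begin{enumerate}[{\rm(a)}]
\item The only orbit which follows $x$ on $\Z$ is $z_j\equiv0$.
\item If $|z_0|\leq\rho$ and $z_0$ follows $x$ on $[0,\infty)$, then $|z_0^u|\leq|z_0^s|$, and $z_0$ is joined to $0$ by a {\em stable arc} whose $j$-th image has length at most $C|z_0|e^{-\chi j/2}$. The symmetric statement for negative times gives {\em unstable arcs}.
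\item Suppose also $L^*(f^nx)\leq L_0$. For $(\alpha,\beta)\in[-\rho,\rho]^2$, exactly one orbit follows $x$ on $[0,n]$ with $z_0^s=\alpha$ and $z_n^u=\beta$. It depends smoothly on $(\alpha,\beta)$, and $|\partial z_0^u/\partial\beta|\asymp|A^ne^u(x)|^{-1}$.
\end{enumerate}
\end{lem}

\subsection*{Choice of the base}
Let $\nu_i:=\iota_*\mu_i$. This measure is ergodic, so it is carried by the suspension $\Sigma_{i,r}$ of an irreducible component $\Sigma_i$.

Almost every point for $\mu_i$ has exactly one pre-image in $\Sigma_{i,r}^\#$. Otherwise we could spread $\mu_i$ evenly over the pre-images not given by $\iota$, as in the lifting procedure of \cite[\S6]{LS}. This would give a second measure of entropy $h$ on $\Sigma_{i,r}$.

Fix $\un R^i\in\Sigma_i^\#$ s.t.\ $(\un R^i,0)$ is its own only partner in $\Sigma_{i,r}$. Let $B_i$ be the set of paths in $\Sigma_i$ which agree with $\un R^i$ on $[-m,m]$. Let $\mathcal C_i$ be the family of projections of the closed orbits of $\sigma_r$ which cross $B_i\times\{0\}$. The word which defines $B_i$ plays the role of a magic word in \cite{Bz}.

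\begin{prop}\label{PropCode}
The following holds for all large $m$.
\begin{enumerate}[{\rm(a)}]
\item $\wh\pi$ is a length-preserving bijection from the closed orbits which cross $B_i\times\{0\}$ onto $\mathcal C_i$.
\item The following families are exceptional: the orbits in no $\mathcal C_i$; the orbits in two different $\mathcal C_i$; the orbits in $\mathcal C_i$ whose lift crosses $B_i\times\{0\}$ only once.
\end{enumerate}
\end{prop}

\begin{proof}
(a) It is enough to show that if $\un R\in B_i$ is periodic, then $(\un R,0)$ has no other partner $z'$ in $\Sigma_{i,r}$. By Lemma \ref{LemProper}, for large $m$ any such $z'$ is close to $(\un R^i,0)$. So $z'=\sigma_r^t(\un S,0)$ with $S_0=R_0$ and $|t|$ small. Both $\wh\pi(\un S)$ and $x:=\wh\pi(\un R)$ lie in one transverse disc, so $t=0$.

Write $\un R=w^\infty$ and $\un S=(w')^\infty$, where $w,w'$ are loops at $R_0$. Suppose $\un R\neq\un S$. Then the paths $\cdots ww.w^jw'w'\cdots$, $j\geq0$, are regular and pairwise distinct. On each of its loops, such a path agrees with a code of $x$, so its image follows $x$ on $\Z$. By Lemma \ref{LemHP}(a) all these paths project to $x$. This contradicts Theorem \ref{ThmBCL}(1).

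(b) Let $\gamma_n$ be a typical sequence, with $\mu_{\gamma_n}\to\mu$. For large $n$ choose any periodic lift of $\gamma_n$. By Lemma \ref{LemTyp} and Theorem \ref{ThmBCL}(4), the invariant measures on the lifts are tight. Every limit $\nu$ projects to $\mu$, so it has entropy $h$.

If $\gamma_n\in\mathcal C_i$ we take the lifts in $\Sigma_{i,r}$. Then $\nu=\nu_i$ and $\mu=\mu_i$. So the $\gamma_n$ cannot also lie in another $\mathcal C_j$. Moreover, $\nu_i$ gives positive mass to the open set $O_i:=\{(\un R,t):\un R\in B_i,\ 0<t<r(\un R)\}$, so the number of crossings tends to infinity.

For the first family, let $\nu'$ be any ergodic lift of some $\mu_i$. Choose a regular $z'$ in its support which has exactly one partner in $\Sigma_{i,r}$, this partner being in $O_i$. By Lemma \ref{LemProper}, $z'$ has an open neighborhood $U(\nu')$ s.t.\ all partners in $\Sigma_{i,r}$ of its regular points lie in $O_i$.

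If $U(\nu')$ is small, its periodic points lie in the irreducible component of $z'$, which is the support of $\nu'$. They are therefore limits of points which have partners in $\Sigma_{i,r}$. By Lemma \ref{LemProper} they have such partners too. So they project into orbits of $\mathcal C_i$.

The union of the sets $U(\nu')$ is open, and it has positive measure for almost every ergodic component of $\nu$. Hence the lift of $\gamma_n$ meets it for infinitely many $n$, and then $\gamma_n\in\bigcup_i\mathcal C_i$.
\end{proof}

\section{The temporal distance}

\subsection*{The induced shift}
Fix $i$, and let $\cA$ be the countable set of first return words to $B_i$. The paths in $B_i$ which return to $B_i$ infinitely often in both directions form the full shift $\cA^\Z$. We write its points as $p.x$ (past and future), and keep the letters $\sigma,\wh\pi$. Since $h>0$, $\cA$ has at least two letters. We name two of them $0$ and $1$.

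Let $\tau$ be the first return time of the flow to $B_i\times\{0\}$, and let $\tau_n$ be its Birkhoff sums. It varies by at most $Ce^{-cn}$ on sequences which agree on $[-n,n]$. For a word $w$, let $\tau(w)$ be the supremum of $\tau_{|w|}$ on the cylinder $[w]$.

Distinct letters $a$ give distinct hyperbolic orbits $a^\infty$, with exponent at least $\chi$ and length $\tau(a)+O(1)$. These orbits form an exceptional family by Proposition \ref{PropCode}. So Theorem \ref{ThmExc} gives $\e_1>0$ s.t.
\begin{equation}\label{EqTail}
\sum_{a\in\cA}e^{-(h-\e_1)\tau(a)}<\infty.
\end{equation}
The suspension of $\tau$ has entropy $h$, attained by $\nu_i$. By Abramov's formula and the variational principle, the pressure of $-h\tau$ is zero.

\hd{Expansion of a word:} Let $J(w)$ be the supremum of $|A^{\tau_{|v|}}e^u|$ over all subwords $v$ of $w$ and all points of $[v]$. In particular $J(\varnothing)=1$.

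\medskip
By Theorem \ref{ThmBCL}(3), $|A^{\tau_{|w|}}e^u|$ varies by a bounded factor on $[w]$. It is at least $ce^{\chi\tau(w)}$, because $L$ is bounded on $\wh\pi(\cA^\Z)$. So it is comparable to $J(w)$. The function $J$ does not decrease when a word is extended on either side, and for some $\theta\in(0,1)$,
\begin{equation}\label{EqJ}
J(vw)\asymp J(v)J(w),\qquad c\theta^{-|w|}\leq J(w)\leq e^{C\tau(w)}.
\end{equation}

\hd{Temporal distance:} For pasts $p,p'$ and futures $x,x'$, let
$$
\Delta(p,p';x,x'):=\sum_{j\in\Z}\bigl[\tau\sigma^j(p.x)-\tau\sigma^j(p.x')-\tau\sigma^j(p'.x)+\tau\sigma^j(p'.x')\bigr].
$$

\begin{prop}\label{PropArea}
If $m$ is large, there are $C_0,c_0,N_0,J_0>0$ s.t.\ for all words $w$, pasts $p,p'$ and futures $y,y'$:
\begin{enumerate}[{\rm(a)}]
\item $|\Delta(p,p';wy,wy')|\leq C_0/J(w)$.
\item $|\Delta(p,p';wy,wy')|\geq c_0/J(w)$, provided that $J(w)\geq J_0$, that $p,p'$ end with $0^{N_0},1^{N_0}$ respectively, and that $y,y'$ begin with $0^{N_0},1^{N_0}$ respectively.
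\end{enumerate}
\end{prop}

\begin{proof}
We express $\Delta$ as an area, as in \cite{KB}. On $\wh\pi(\cA^\Z)$ and its images up to time one we have $L^*\leq L_0$, with $L_0$ independent of $m$. The diameter of $\wh\pi(\cA^\Z)$ tends to zero as $m\to\infty$. So Lemma \ref{LemHP} applies.

Consider the four points $\wh\pi(p.wy)$, $\wh\pi(p'.wy)$, $\wh\pi(p'.wy')$, $\wh\pi(p.wy')$. Join those with the same future by stable arcs. Join those with the same past by the pre-images of the unstable arcs at the end of the word $w$. Slide the arcs along the flow into the transverse disc which contains $\wh\pi(B_i)$. This gives a closed loop $\Gamma$.

A flow holonomy $g$ with flight time $t_g$ satisfies $dt_g=g^*\lambda-\lambda$. Integrate this over a stable arc, let $g$ be the $j$-th return, and let $j\to\infty$. The image of the arc shrinks to a point. So the integral of $\lambda$ over the stable arc from $\wh\pi(p.x)$ to $\wh\pi(p'.x)$ is $\sum_{j\geq0}[\tau\sigma^j(p.x)-\tau\sigma^j(p'.x)]$. The unstable arcs give the sums over $j<0$ in the same way. Adding, we get $\Delta=\oint_\Gamma\lambda$. This integral does not change when $\Gamma$ slides along the flow.

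Let $o:=\wh\pi(p.wy)$, $n:=\lceil\tau_{|w|}(p.wy)\rceil$ and $d_j:=\min\{j,n-j\}$. The corners of $\Gamma$ stay within $C\e_0L^{-12}$ of the orbit of $o$ on $[0,n]$. At time $j$ the sides have length at most $\kappa_me^{-\chi d_j/2}$, where $\kappa_m\to0$ as $m\to\infty$. Also $L(f^jo)\leq L_0e^{\e_0d_j}$. So for large $m$ all of $\Gamma$ follows $o$ on $[0,n]$, and it lies in the square of parameters $(\alpha,\beta)$ of Lemma \ref{LemHP}(c).

By that lemma, on this square
$$
d\lambda=\vartheta\,d\alpha\wedge d\beta,\qquad|\vartheta|\asymp1/J(w),
$$
and $\vartheta$ has constant sign. By Stokes' theorem, $\Delta=\oint_\Gamma\bigl(\int_0^\alpha\vartheta\bigr)d\beta$.

The coordinates $\alpha,\beta$ have bounded total variation on $\Gamma$. The variation of $\beta$ on the stable sides, and of $\alpha$ on the unstable sides, is $O(e^{-\chi n/2})$. Let $\alpha_*$ be the first coordinate of $\wh\pi(p'.wy)$, and let $\beta_*$ be the second coordinate of $\wh\pi(p.wy')$. Then
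$$
\Delta=\int_0^{\beta_*}\!\!\int_0^{\alpha_*}\vartheta\,d\alpha\,d\beta+O\bigl(e^{-\chi n/2}/J(w)\bigr).
$$
This proves (a).

For (b), note that $n$ is large when $J(w)$ is, so it is enough to bound $|\alpha_*|$ and $|\beta_*|$ from below. By Lemma \ref{LemHP}(b), $|\beta_*|\asymp\operatorname{dist}(\wh\pi(pw.y),\wh\pi(pw.y'))$. As $p$ ranges over all pasts, the forward orbits of the points $\wh\pi(p.0^\infty)$ converge uniformly to one closed orbit. Those of the points $\wh\pi(p.1^\infty)$ converge uniformly to a different one. So these two sets of points are at positive distance. By the H\"older continuity of $\wh\pi$, $|\beta_*|\geq c$ if $N_0$ is large. The bound for $\alpha_*$ is symmetric.
\end{proof}

\subsection*{A one-sided roof}
We use Sina{\u\i}'s reduction. Fix a past $p_*$ and a future $x_*$, and set
$$
\Omega(p.x):=\sum_{j\geq0}[\tau\sigma^j(p.x)-\tau\sigma^j(p_*.x)]-\sum_{j<0}[\tau\sigma^j(p_*.x)-\tau\sigma^j(p_*.x_*)].
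$$
This function is bounded and H\"older. From now on we replace $\tau$ by $\tau-\Omega+\Omega\circ\sigma$. This does not change $\Delta$, the lengths of closed orbits, or the pressure, and it changes $\tau(w)$ by $O(1)$.

The new $\tau$ depends only on the future. By telescoping, it satisfies $\sum_{j<0}[\tau\sigma^j(p_*.x)-\tau\sigma^j(p_*.x')]=0$ for all $x,x'$. Hence for every word $v$ of length $n$,
\begin{equation}\label{EqOne}
\tau_n(vx)-\tau_n(vx')=\Delta(p_*v,p_*;x,x').
\end{equation}
Subtracting two such identities gives
\begin{equation}\label{EqUNI}
[\tau_N(0^Nx)-\tau_N(1^Nx)]-[\tau_N(0^Nx')-\tau_N(1^Nx')]=\Delta(p_*0^N,p_*1^N;x,x').
\end{equation}

\part{Counting}

\section{Cancellation at high frequencies}

Give $\cA^\N$ the ultrametric $d(x,x'):=1/J(w)$, where $w$ is the longest common prefix of $x,x'$. Let $\Lip$ be the space of bounded Lipschitz functions. For $|b|\geq1$ set $\|u\|_b:=\sup|u|+\Lip(u)/|b|$. By (\ref{EqTail}), (\ref{EqOne}) and Proposition \ref{PropArea}(a), the operators
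$$
\cL_su(x):=\sum_{a\in\cA}e^{-s\tau(ax)}u(ax)
$$
act on $\Lip$, and are holomorphic in $s$ for $\operatorname{Re}s>h-\e_1$.

We use the Ruelle-Perron-Frobenius theorem for summable H\"older potentials with zero pressure on a countable full shift \cite[Ch.~2]{MU}. It gives a probability measure $\nu$ with $\cL_h^*\nu=\nu$, and a function $\psi\asymp1$, s.t.\ $\cL_h^nu\to\psi\,\nu(u)$ uniformly and exponentially fast for bounded H\"older $u$. By (\ref{EqJ}) this applies to $u\in\Lip$. Since $\psi=\lim\cL_h^n1$, it belongs to $\Lip$.

The measure $\m:=\psi\nu$ is shift invariant, and
\begin{equation}\label{EqGibbs}
\m[w]\asymp e^{-h\tau(w)},\qquad\m[vw]\asymp\m[v]\,\m[w].
\end{equation}
Set $\cP_bu:=\psi^{-1}\cL_{h+ib}(\psi u)$. Then $\cP_b^nu(x)=\sum_{|v|=n}g_v(x)e^{-ib\tau_n(vx)}u(vx)$, where $g_v>0$ and $\sum_{|v|=n}g_v=1$. Enlarging $C_0\geq1$, we have for $|v|=n$
\begin{equation}\label{EqLip}
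\begin{gathered}
|\tau_n(vx)-\tau_n(vx')|+|\log g_v(x)-\log g_v(x')|\leq C_0d(x,x'),\\
d(vx,vx')\leq C_0\theta^nd(x,x').
\end{gathered}
\end{equation}
Consequently, for $|b|\geq1$,
\begin{equation}\label{EqLY}
\Lip(\cP_b^nu)\leq C|b|\sup|u|+C\theta^n\Lip(u).
\end{equation}

\begin{thm}\label{ThmDol}
There are $b_0,c,C>0$ s.t.\ $\|\cP_b^n\|_b\leq Ce^{-cn}$ whenever $|b|\geq b_0$ and $n\geq C\log|b|$.
\end{thm}

\begin{proof}
We may assume $b>0$, $c_0\leq1$ and $\|u\|_b\leq1$. Let $C_1:=2+6C_0$, and fix $N\geq N_0$ s.t.
$$
32C_1C_0\theta^N\leq c_0.
$$
We will choose a large $\Lambda$ in step 3, and then a small $\eta\leq\frac12$. None of these constants depends on $b$.

Put $B:=C_0b$ and $u_j:=\cP_b^{jN}u$. Call $x,x'$ {\em close} if $d(x,x')\leq1/B$. Let $w^-$ denote $w$ without its last letter. Call $w$ {\em resonant} if $J(w^-)<B\leq J(w)$ and the last letter $a$ of $w$ has $J(a)\leq\Lambda$. In this case $J(w)\leq C\Lambda B$.

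We construct positive functions $H_j$, with $H_0=1$, s.t.\ for all close $x,x'$,
\begin{equation}\label{EqInd}
|u_j|^2\leq H_j,\quad H_j(x')\leq2H_j(x),\quad|u_j(x)-u_j(x')|\leq C_1b\,d(x,x')\sqrt{H_j(x)}.
\end{equation}

\hd{Step 1: Cancellation.} Assume (\ref{EqInd}) for $j$. For $a\in\{0,1\}$ let
$$
z_a(x):=e^{-ib\tau_N(a^Nx)}u_j(a^Nx),\qquad S(x):=H_j(0^Nx)+H_j(1^Nx).
$$
We claim that there is $\eta_1=\eta_1(\Lambda)\in(0,\frac12)$ s.t.\ for every resonant $w$,
\begin{equation}\label{EqCancel}
2\operatorname{Re}(z_0\overline{z_1})\leq(1-\eta_1)S\quad\text{on all of }[w0^{N_0}]\text{ or on all of }[w1^{N_0}].
\end{equation}

Suppose the inequality fails at some $x\in[w0^{N_0}]$ and at some $x'\in[w1^{N_0}]$. Since $2|z_0z_1|\leq S$, the argument of $z_0\overline{z_1}$ is $O(\sqrt{\eta_1})$ at both points. Since $|z_0z_1|\geq S/4$ and $|z_a|^2\leq S$ there, we also have $|z_a|\geq\sqrt S/4$.

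By (\ref{EqInd}) and (\ref{EqLip}), the argument of $u_j(a^N\cdot)$ then changes from $x$ to $x'$ by at most $8C_1C_0\theta^Nb/J(w)\leq c_0b/4J(w)$. By (\ref{EqUNI}) and Proposition \ref{PropArea}, the exponential factors change the argument of $z_0\overline{z_1}$ by an amount between $c_0b/J(w)$ and $1$ in absolute value. So the total change is between $c_0b/2J(w)\geq c/\Lambda$ and $2$ in absolute value. For small $\eta_1$ this is a contradiction.

\hd{Step 2: The majorants.} For each resonant $w$ choose $q_j(w)\in\{0^{N_0},1^{N_0}\}$ as in (\ref{EqCancel}), and let $E_j$ be the union of the cylinders $[wq_j(w)]$. For $|v|=N$, put $\kappa_j(vx):=1-\eta$ if $v\in\{0^N,1^N\}$ and $x\in E_j$, and $\kappa_j(vx):=1$ otherwise. Define
$$
H_{j+1}:=\cP_0^N(\kappa_jH_j).
$$

Let $g>0$ be a lower bound for $g_{0^N}$ and $g_{1^N}$. We use the variance identity $\sum g_v|z_v|^2-|\sum g_vz_v|^2=\sum_{\{v,v'\}}g_vg_{v'}|z_v-z_{v'}|^2$, and keep only the terms of the words $0^N,1^N$. This gives
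$$
\cP_0^NH_j-|u_{j+1}|^2\geq g^2\bigl(S-|z_0|^2-|z_1|^2+|z_0-z_1|^2\bigr)=g^2\bigl(S-2\operatorname{Re}(z_0\overline{z_1})\bigr).
$$
The right side is non-negative, and it is at least $g^2\eta_1S$ on $E_j$. So $|u_{j+1}|^2\leq H_{j+1}$ if $\eta\leq g^2\eta_1$.

For the second inequality in (\ref{EqInd}), write $H_{j+1}=\cP_0^{(j+1)N}\bigl(\prod_{l\leq j}\kappa_l\circ\sigma^{lN}\bigr)$. Each $E_l$ is a union of cylinders with $J\leq C\Lambda B$. So its indicator takes the same value at two points whose distance is less than $1/(C\Lambda B)$. By (\ref{EqLip}), at corresponding pre-images of close points $x,x'$, only the last $l_0=l_0(\Lambda)$ factors of the product can differ. Thus $H_{j+1}(x')/H_{j+1}(x)\leq e^{1/b}(1-\eta)^{-l_0}\leq2$ for small $\eta$.

Finally, (\ref{EqLip}), (\ref{EqInd}) and the Cauchy-Schwarz inequality give, for close $x,x'$,
$$
|u_{j+1}(x)-u_{j+1}(x')|\leq(C_1C_0\theta^N+3\sqrt2C_0)\,b\,d(x,x')\sqrt{\cP_0^NH_j(x)}.
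$$
Since $\cP_0^NH_j\leq2H_{j+1}$, this completes the induction.

\hd{Step 3: The majorants decay.} We show that for $n\geq\log b$,
\begin{equation}\label{EqDecay}
\int H_n\,d\m=\int\prod_{j<n}\kappa_j\circ\sigma^{jN}\,d\m\leq3e^{-cn}.
\end{equation}
Sample $x$ from $\m$, revealing its letters from left to right. Call $j<n$ {\em special} if $x_{[jN,(j+1)N)}\in\{0^N,1^N\}$. By (\ref{EqGibbs}) this has conditional probability at least some $p>0$, given the earlier letters. So outside a set of measure $e^{-cn}$ there are at least $pn/2$ special indices.

Let $t_j$ be the first $t$ with $J(x_{[(j+1)N,t)})\geq B$. These are non-decreasing stopping times, and $t_j\leq Cn$ by (\ref{EqJ}). If $j<j'$ and $t_j=t_{j'}=t$, then
$$
J(x_{[(j+1)N,t-1)})<B\leq CJ(x_{[(j'+1)N,t-1)})\,J(x_{t-1}).
$$
So by (\ref{EqJ}), a value $t$ is taken by at most $C\log(2J(x_{t-1}))$ indices.

Call $j$ {\em good} if it is special and $x_{[(j+1)N,t_j)}$ is resonant. The number of special indices which are not good is at most
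$$
Y:=C\sum_{t<Cn}\log(2J(x_t))\,1_{\{J(x_t)>\Lambda\}}.
$$
By (\ref{EqTail}), (\ref{EqJ}) and (\ref{EqGibbs}), $\sum_a\m[a]J(a)^\zeta<\infty$ for small $\zeta>0$. Conditioning letter by letter, we find $\zeta'>0$, independent of $\Lambda$, s.t.\ $\int e^{\zeta'Y}d\m\leq(1+o(1))^{Cn}$ as $\Lambda\to\infty$. Fix $\Lambda$ so large that $\m\{Y>pn/4\}\leq e^{-cn}$.

Outside a set of measure $2e^{-cn}$ there are now at least $pn/4$ good indices. Their stopping times take each value boundedly many times. Select good indices greedily from left to right, keeping their stopping times at least $N_0$ apart. This selects at least $c'n$ indices, for some $c'>0$.

At the stopping time of a selected index $j$, the word $w=x_{[(j+1)N,t_j)}$ is known. By (\ref{EqGibbs}), the next $N_0$ letters equal $q_j(w)$ with conditional probability at least some $p_0>0$. When they do, $\kappa_j(\sigma^{jN}x)=1-\eta$. Conditioning successively at the first $\lceil c'n\rceil$ selected times bounds the integral by $2e^{-cn}+(1-\eta p_0)^{c'n}$. This proves (\ref{EqDecay}).

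\hd{Step 4: From integrals to norms.} By (\ref{EqDecay}), $\int|u_n|\,d\m\leq Ce^{-cn}$ for $n\geq\log b$. By (\ref{EqLY}), $\Lip(u_n)\leq Cb$. The exponential convergence of $\cP_0^n$ then gives
$$
\sup|\cP_b^nu_n|\leq\sup\cP_0^n|u_n|\leq Ce^{-cn}+Cbe^{-cn}.
$$
For $n\geq C\log b$ this is at most $Ce^{-cn/2}$. Applying (\ref{EqLY}) to at least $n$ further iterates gives the same kind of bound for $\|\cdot\|_b$.
\end{proof}

\section{Counting simple closed orbits}\label{SecCount}

\subsection*{Discussion}
Theorem \ref{ThmMain} implies that the product $\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1}$ over the $K$--nondegenerate orbits extends meromorphically to a half plane $\operatorname{Re}s>h-\e$. It has no zeros there, and its only pole is at $h$, of order $k$. The form of the theorem cannot be improved in the following two respects.
\begin{enumerate}[(1)]
\item {\em It fails for general flows.} Following Ruelle \cite{R1}, suspend Smale's horseshoe diffeomorphism of $S^2$ under a smooth roof equal to $1$ and to $\sqrt2$ near the two halves of the horseshoe. The measure of maximal entropy is unique and mixing. The horseshoe has zeta function $(1-e^{-s}-e^{-\sqrt2s})^{-1}$. By almost periodicity, this has non-real poles whose real parts tend to $h$.
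\item {\em The ratio $\e/h$ has no positive lower bound.} Small Laplace eigenvalues of hyperbolic surfaces produce secondary terms with exponents arbitrarily close to $h$ \cite{H}.
\end{enumerate}
Our $\e$ is not effective, and we do not determine which flows outside the Reeb class have a power saving.

\subsection*{Preparations for the proof}
Fix $i$, and let
$$
Z(s):=\sum_{\gamma\in\mathcal C_i}\sum_{l\geq1}\ell(\gamma)e^{-sl\ell(\gamma)}=\sum_{n\geq1}\sum_{\sigma^nx=x}\tau(x)e^{-s\tau_n(x)}\qquad(\operatorname{Re}s>h).
$$
The second equality is Proposition \ref{PropCode}(a).

\begin{lem}\label{LemZ}
There is $\e>0$ s.t.\ $Z(s)-\frac1{s-h}$ extends holomorphically to $|\operatorname{Re}s-h|\leq\e$, and is $O((1+|s|)^C)$ there.
\end{lem}

\begin{proof}
The pressure of $-t\tau$ is continuous near $t=h$, and vanishes at $h$. So if $\e$ is small, the sums $\theta^n\sum_{|w|=n}e^{-\operatorname{Re}(s)\tau(w)}$ decay exponentially in $n$, uniformly in the strip.

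Let $x_w:=w^\infty$ and $\Pi_nu:=\sum_{|w|=n}u(x_w)1_{[w]}$. The operator $\cL_s^n\Pi_n$ is a norm-convergent sum of rank one operators, and
$$
\|\cL_s^n(I-\Pi_n)\|\leq C(1+|s|)\theta^n\sum_{|w|=n}e^{-\operatorname{Re}(s)\tau(w)}.
$$
So $\cL_s$ has essential spectral radius less than one, and $(I-\cL_s)^{-1}$ is meromorphic in the strip.

The eigenvalue $1$ of $\cL_h$ is simple, and its derivative in $s$ is $-\int\tau\,d\m$. So the pole at $h$ is simple, with residue $u\mapsto\psi\,\nu(u)/\int\tau\,d\m$.

There is no other pole with $\operatorname{Re}s=h$. Indeed, suppose $\cP_bu=u\neq0$ with $b\neq0$. Then $|u|\leq\cP_0|u|$, so $|u|$ is constant, and equality in the triangle inequality gives $e^{-ib\tau}u=u\circ\sigma$. By (\ref{EqUNI}), $e^{ib\Delta(p_*0^N,p_*1^N;x,x')}\to1$ as $N\to\infty$. This contradicts Proposition \ref{PropArea} for $x=w0^\infty$, $x'=w1^\infty$ and $J(w)$ large.

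Now let $|b|$ be large, and let $n:=\lceil C\log(2|b|)\rceil$ with $C$ as in Theorem \ref{ThmDol}. On the disc $|s-h-ib|\leq\e_1/2$, the subharmonic function $\log\|\cL_s^n\|_b$ is at most $Cn$. On its vertical diameter it is at most $C-cn$. Apply the two constants theorem on each half disc. For small $\e$ it gives $\|\cL_{t+ib}^n\|_b\leq\frac12$ whenever $|t-h|\leq\e$. Hence $\|(I-\cL_{t+ib})^{-1}\|\leq|b|^C$. After shrinking $\e$, the only pole in the strip is $h$.

We pass to periodic points by Ruelle's telescoping argument \cite{R2}. Define $\delta_w(u):=u(x_w)$ if $|w|=1$, and $\delta_w(u):=u(x_w)-u(x_{w^-})$ if $|w|>1$. These functionals have norm at most $C\theta^{|w|}$, and
$$
\sum_{\sigma^nx=x}\tau(x)e^{-s\tau_n(x)}=\sum_{|w|=n}\cL_s^n(\tau1_{[w]})(x_w)=\sum_{1\leq|w|\leq n}\delta_w\bigl(\cL_s^n(\tau1_{[w]})\bigr).
$$
Summing over $n$ gives
$$
Z(s)=\sum_{|w|\geq1}\delta_w\bigl((I-\cL_s)^{-1}\cL_s^{|w|}(\tau1_{[w]})\bigr).
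$$
If $a$ is the first letter of $w$, then $\|\cL_s^{|w|}(\tau1_{[w]})\|\leq C(1+|s|)(1+|\tau(a)|)e^{-\operatorname{Re}(s)\tau(w)}$. So the series converges in the strip, and it has polynomial growth there. Telescoping again, its residue at $h$ is
$$
\frac1{\int\tau\,d\m}\lim_{n\to\infty}\sum_{|w|=n}\psi(x_w)\,\nu(\tau1_{[w]})=1.\qedhere
$$
\end{proof}

\subsection*{Proof of Theorems \ref{ThmLower} and \ref{ThmMain}}
Let $S(T)$ be the sum of $\ell(\gamma)$ over the pairs $(\gamma,l)$ with $\gamma\in\mathcal C_i$, $l\geq1$ and $l\ell(\gamma)\leq T$. Let $g$ be a smooth probability density supported in $[0,1]$, with Laplace transform $\wh g$, and let $g_\kappa(t):=\kappa^{-1}g(t/\kappa)$. By Laplace inversion,
$$
(S*g_\kappa)(T)=\frac1{2\pi i}\int_{\operatorname{Re}s=h+\e}Z(s)\,\wh g(\kappa s)\,e^{sT}\,\frac{ds}s.
$$
Move the contour to $\operatorname{Re}s=h-\e$, using Lemma \ref{LemZ} and the rapid decay of $\wh g$. This gives
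$$
(S*g_\kappa)(T)=\frac{e^{hT}}h(1+O(\kappa))+O(\kappa^{-C}e^{(h-\e)T}).
$$
Since $S$ is non-decreasing, $(S*g_\kappa)(T)\leq S(T)\leq(S*g_\kappa)(T+\kappa)$. Taking $\kappa:=e^{-\e T/(C+1)}$, we get $S(T)=e^{hT}/h+O(e^{(h-\e')T})$ for some $0<\e'<h/2$. The terms with $l\geq2$ contribute $O(Te^{hT/2})$. By partial summation,
$$
\#\{\gamma\in\mathcal C_i:\ell(\gamma)\leq T\}=\li(e^{hT})+O(e^{(h-\e')T}).
$$

The orbits in $\mathcal C_i$ have exponent at least $\chi$, so all but finitely many of them are $K$--nondegenerate. By Proposition \ref{PropCode}(b) and Theorem \ref{ThmExc}, all but $O(e^{h'T})$ of the $K$--nondegenerate orbits of length at most $T$ lie in exactly one $\mathcal C_i$. Here $h'<h$ does not depend on $K$. Summing over $i=1,\dots,k$ gives the formula for $\pi_K(T)$.

Let $0<\chi'<h$. The orbits with exponent larger than $\chi'$ are all $K$--nondegenerate for some $K$, because lengths are bounded away from zero. The remaining orbits form an exceptional family, by Lemma \ref{LemTyp}. So Theorem \ref{ThmExc} gives the last statement of Theorem \ref{ThmMain}. Theorem \ref{ThmLower} follows by subtracting the formulas for $\pi_1(T)$ and $\pi_1(T')$, since $k\geq1$.\hfill$\Box$

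\section*{Appendix A: Standard proofs}

\subsection*{Proof of Lemma \ref{LemMark}}
If $P_\gamma$ has real eigenvalues, take an eigenvector $v$ for an eigenvalue of modulus at least one. Start at the time in $[0,\ell]$ where $|A^tv|$ is smallest.

Otherwise $\xi|_\gamma$ has an invariant Euclidean norm $\|\cdot\|$. Let $a(y):=\max_{0\neq v\in\xi_y}|v|/\|v\|$, and let $x$ minimize $a$ on $\gamma$. For each integer $0\leq j\leq\ell+1$ there is a line $E_j\subset\xi_x$ s.t.\ $|A^jv|\geq a(f^jx)\sin\angle(v,E_j)$ whenever $\|v\|=1$, the angle being measured in $\|\cdot\|$. Choose $v$ at an angle at least $c/\ell$ from all the $E_j$. Then $|A^tv|\geq ca(x)/\ell$ on $[0,\ell]$, while $|v|,|A^\ell v|\leq a(x)$. Take $v_\gamma:=v/|v|$.\hfill$\Box$

\subsection*{Proof of Lemma \ref{LemYom}}
We use the algebraic lemma \cite{G,Bu1}. If $Q$ is a polynomial map of degree at most $r$ from $[0,1]^3$ to a fixed Euclidean space, then the pre-image of a unit ball is covered by the images of at most $C(r)$ self-maps $\theta$ of the cube, s.t.\ the derivatives of orders $1,\dots,r$ of $\theta$ and of $Q\theta$ are at most one.

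Let $\Lambda:=\max\{1,\sup\|df^N\|\}$. For small $\delta$ the chain rule gives $\|D^r(f^N\phi)\|\leq C(r)\Lambda\delta$, because the terms with higher derivatives of $f^N$ carry a factor $\delta^2$. Cut the cube into $C(r)\Lambda^{3/r}$ equal cubes in case (a), and into $B^3$ times as many in case (b). Rescale each of them to unit size. Then $G:=\delta^{-1}f^N\phi$ is within $C(r)$, in the $C^r$ norm, of a polynomial $Q$ of degree less than $r$.

In case (a), $Q$ maps our set into a ball of radius $C(r)$. The algebraic lemma gives $C(r)$ maps $\theta$ s.t.\ the derivatives of $G\theta$ are at most $C(r)$. One more bounded subdivision makes $\theta$ admissible and $f^N\phi\theta$ a $\delta$--chart.

In case (b), $\|DQ\|\leq C(r)$ on our set. Apply the algebraic lemma to $DQ$. We get $C(r)$ maps $\theta$ on which $DQ$ is bounded, so that $Q\theta$ has bounded oscillation. Hence $G$ maps our set into $C(r)$ unit balls, and we continue as in case (a).

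Finally, $C(r)\Lambda^{3/r}\leq e^{\eta N}$ if $r$, and then $N$, are large.\hfill$\Box$

\subsection*{Proof of Lemma \ref{LemHP}}
Tangent vectors, and differences of orbits which follow $x$, evolve by matrices within $\e_0^{1/4}$ of $\operatorname{diag}(a_j,a_j')$. So the cone $\{|z^u|\geq|z^s|\}$ is preserved, and expanded by $e^{\chi/2}$, in forward time. The same holds for the complementary cone in backward time. This gives (a), the inequality in (b), and uniqueness in (c).

For existence in (c), consider the equations
\begin{align*}
z_j^s&=a_{j-1}'\cdots a_0'\,\alpha+\sum_{0\leq l<j}a_{j-1}'\cdots a_{l+1}'\,G_l^s(z_l),\\
z_j^u&=(a_j\cdots a_{n-1})^{-1}\beta-\sum_{j\leq l<n}(a_j\cdots a_l)^{-1}G_l^u(z_l).
\end{align*}
Let $d_j:=\min\{j,n-j\}$. Since $L(f^jx)\leq L_0e^{\e_0d_j}$, the sequences with $|z_j|\leq2\rho e^{-\chi d_j/2}$ (in the maximum norm) lie in the boxes when $\rho$ is small. The right sides define a contraction of this set of sequences. Its fixed point is smooth in $(\alpha,\beta)$.

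The vector $\partial z_0/\partial\beta$ has zero stable part, so it stays in the unstable cone. Its unstable part is multiplied at step $j$ by $a_j(1+O(|z_j|^{1/2}))$. These errors are summable, and $\prod_{j<n}|a_j|\asymp|A^ne^u|$. This proves (c).

The same equations with $n=\infty$ and $\beta=0$, as $\alpha$ runs from $0$ to $z_0^s$, give the arc in (b). Its chords stay in the stable cone, so they contract by $e^{-\chi/2}$ at each step.\hfill$\Box$

\end{document}
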